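\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Leaf distortion of $\R$--covered foliations]{Leaf distortion of $\R$--covered foliations of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


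\begin{abstract}
In this paper, we determine the distortion functions of leaves of $\R$--covered foliations of closed hyperbolic $3$--manifolds. Up to equivalence, they are exactly the positive functions with $f(n+1)\ge 2f(n)$. Every closed hyperbolic $3$--manifold has a finite cover in which all of these functions are realized by smooth foliations arbitrarily close to a fibration. In particular, the distortion need not be bounded by any recursive function. This gives a negative answer to Calegari's question of whether such leaves are at most exponentially distorted.
\end{abstract}

\maketitle

\section{Introduction}

When a foliation of a closed manifold is lifted to the universal cover, each leaf carries two metrics: its own path metric and the restriction of the ambient metric. The gap between them is measured by the distortion of the leaf, which is the analogue for foliations of the distortion of a subgroup. More precisely, let $\F$ be a taut foliation with smooth leaves of a closed Riemannian $3$--manifold $M$, and let $L$ be a leaf of the lifted foliation $\tilde\F$ of the universal cover $\tilde M$. The \emph{distortion} of $L$ is the function
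\[
\Delta_L(n)=\sup\bigl\{\, d_L(x,x') \bigm| x,x'\in L \text{ and } d_{\tilde M}(x,x')\le n \,\bigr\}.
\]
Its equivalence class (Definition~\ref{def:equiv}) is independent of the metric on $M$.

The foliation $\F$ is \emph{$\R$--covered} if the leaf space of $\tilde\F$ is homeomorphic to $\R$. These are exactly the taut foliations for which one finite function bounds the distortion of all leaves (see \cite{Cal00}, \cite{Cal02}). The bound comes from a compactness argument, which says nothing about its size. The first question below was asked by Calegari in \cite[Section~5]{Cal00}, and the second is its natural refinement.

\begin{prob}\label{prob:main}
Let $\F$ be an $\R$--covered foliation of a closed hyperbolic $3$--manifold. Are the leaves of $\tilde\F$ at most exponentially distorted? Which functions arise as their distortion?
\end{prob}

If $\F$ is a fibration over the circle, then the distortion is exponential (see \cite{Mit98b}). General $\R$--covered foliations have much in common with fibrations. Most notably, Calegari \cite{Cal00} and Fenley \cite{Fen02}, extending work of Thurston \cite{Thu97}, proved that the transversely oriented ones admit regulating pseudo-Anosov flows. On the other hand, Calegari \cite{Cal99} found examples in which two leaves of $\tilde\F$ can be at infinite Hausdorff distance. In \cite{Cal02} he also constructed product foliations of the Euclidean and hyperbolic planes with bounded geometry whose leaves are non-recursively distorted. That construction does not provide a cocompact group of symmetries. As far as we know, no superexponential example was known on a closed hyperbolic $3$--manifold.

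We solve both parts of Problem~\ref{prob:main}. Call a function $f\colon\N\to(0,\infty)$ \emph{expanding} if $f(n+1)\ge 2f(n)$ for all $n$. Equivalently, $f$ is the product of $2^n$ and an arbitrary positive non-decreasing function.

\begin{thm}\label{general}
A non-decreasing function is equivalent to the distortion of a leaf of an $\R$--covered foliation of a closed hyperbolic $3$--manifold if and only if it is equivalent to an expanding function.
\end{thm}

For example, the functions $n!$, $2^{n^\alpha}$ with $\alpha\ge1$, and $2^{2^n}$ all occur, and so do functions that grow faster than every recursive function. The existence part of Theorem~\ref{general} holds in the following stronger form.

\begin{thm}\label{realization}
Every closed hyperbolic $3$--manifold has a finite cover $M$, fibered over the circle, with the following property. For every expanding function $f$ there is a transversely oriented $\R$--covered $C^\infty$ foliation $\F$ of $M$ such that $\Delta_L\sim f$ for every leaf $L$ of $\tilde\F$. The tangent plane field of $\F$ can be chosen arbitrarily $C^\infty$--close to that of the fibration.
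\end{thm}

Both theorems rest on a formula for the distortion. To a regulating pseudo-Anosov flow we associate a \emph{width function} $W$ (Definition~\ref{def:width}). Roughly, $W(n)$ records how much a fixed transverse rectangle is stretched when it is pushed along the flow onto a leaf at distance $n$.

\begin{thm}\label{technical}
Let $\F$ be a transversely oriented $\R$--covered foliation of a closed orientable hyperbolic $3$--manifold, and let $W$ be the width function of a regulating pseudo-Anosov flow for $\F$. Then $W$ is equivalent to an expanding function, and
\[
\Delta_L\sim W
\]
for every leaf $L$ of $\tilde\F$, with constants independent of $L$.
\end{thm}

The strategy for Theorem~\ref{realization} is as follows. A leaf that is transverse to a suspension flow is stretched exponentially in its height. This is also the source of the doubly exponentially distorted surfaces in mixed $3$--manifolds found by Nguyen \cite{Ngu19}. We therefore look for foliations in which some flow lines take a very long time to reach nearby leaves. We map $\pi_1(M)$ to the right-angled Artin group of a path with four vertices, and let that group act on the line. As in \cite{Cal99}, the action is an amalgam over $\Z^2$ of two periodic actions. Ours depend on infinitely many parameters $\tau_j\in[0,1]$, one for each of a sequence of intervals in the line. The flow crosses the $j$th interval quickly if $\tau_j=0$, while some orbit never crosses it if $\tau_j=1$. A fixed point argument in the Hilbert cube then gives parameters for which all the intervals are crossed, with a prescribed amount of stretching.

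\subsection{Overview}
Section~\ref{sec:prelim} fixes conventions and lists the results on hyperbolic $3$--manifold groups that we need. In Section~\ref{sec:width} we review regulating flows and define the width function. Theorem~\ref{technical} is proved in Section~\ref{sec:technical}, and Theorems~\ref{realization} and~\ref{general} are proved in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

All foliations of $3$--manifolds are of codimension one and of class $C^{\infty,0}$, that is, their leaves are smooth and vary continuously. We write $\N=\{0,1,2,\dots\}$. The letter $C$ denotes a positive integer constant whose value may change from line to line.

\begin{defn}\label{def:equiv}
For non-decreasing functions $f,g\colon\N\to[0,\infty)$, we write $f\preceq g$ if there is $C$ such that $f(n)\le Cg(Cn+C)+Cn+C$ for all $n$. We say that $f$ and $g$ are \emph{equivalent}, and write $f\sim g$, if $f\preceq g$ and $g\preceq f$.
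\end{defn}

The next three theorems are used only in Subsection~\ref{sub:hom}. A subset of a group is \emph{separable} if it is closed in the profinite topology.

\begin{thm}[Agol \cite{Agol13}, Haglund--Wise \cite{HW08}, Minasyan \cite{Min06}]\label{thm:special}
Every closed hyperbolic $3$--manifold has an orientable finite cover that fibers over the circle and whose fundamental group $G$ is that of a compact special cube complex. In $G$, and in each of its finite index subgroups, every quasiconvex subgroup is separable and is a retract of a finite index subgroup, and every product of two quasiconvex subgroups is separable.
\end{thm}

\begin{thm}[Kahn--Markovic \cite{KM12}; see {\cite[Section~4]{BW12}}]\label{thm:KM}
Let $M$ be a closed hyperbolic $3$--manifold. Any two distinct points of the sphere at infinity are separated by the limit circle of a closed quasi-Fuchsian surface subgroup of $\pi_1(M)$.
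\end{thm}

\begin{thm}[Gitik \cite{Git99}]\label{thm:gitik}
Let $A$ and $B$ be quasiconvex subgroups of a hyperbolic group with $A\cap B=\{1\}$. There is a finite set of nontrivial elements such that, whenever finite index subgroups $A'<A$ and $B'<B$ avoid this set, the subgroup $\langle A',B'\rangle$ is quasiconvex and is the free product $A'*B'$.
\end{thm}

\section{The width function of an $\R$--covered foliation}\label{sec:width}

In this section and the next, $M$ is a closed orientable hyperbolic $3$--manifold, $G=\pi_1(M)$, $d$ is the metric on $\tilde M$, and $\F$ is a transversely oriented $\R$--covered foliation. A flow transverse to $\F$ is \emph{regulating} if each of its orbits in $\tilde M$ meets each leaf of $\tilde\F$, necessarily exactly once.

\begin{thm}[Calegari \cite{Cal00}, Fenley \cite{Fen02}]\label{thm:CF}
There is a regulating pseudo-Anosov flow for $\F$.
\end{thm}

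Fix any such flow $\Phi$. The space $\OO$ of its orbits in $\tilde M$ is a plane \cite{FM01}. We identify the leaf space with $\R$ so that the flow points in the increasing direction. Then
\[
\tilde M=\OO\times\R,
\]
the group $G$ acts diagonally, and the leaves are $L_y=\OO\times\{y\}$. The path metric of $L_y$ gives a proper metric $d_y$ on $\OO$, with $d_{gy}(gu,gv)=d_y(u,v)$. We write $\diam_y$ for the diameter in this metric. If $X\subset\OO$ is compact and $y$ stays in a compact interval, then $\diam_y(X)$ is bounded, as one sees by using finitely many foliation charts.

The plane $\OO$ carries $G$--invariant stable and unstable singular foliations, with a discrete set of singular points. A leaf of these foliations is \emph{regular} if it contains no singular point, and it is then a properly embedded line. An \emph{unstable arc} is a compact subarc of a regular unstable leaf, and a \emph{stable arc} is defined likewise. A \emph{rectangle} is an embedded copy of $[0,1]^2$ whose horizontal fibers lie in unstable leaves and whose vertical fibers lie in stable leaves. All but countably many of its fibers lie in regular leaves, and we call these fibers regular. Every nonsingular point is interior to arbitrarily small rectangles, and every point has a neighborhood that is a finite union of rectangles.

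The next proposition collects the known properties of $\Phi$ that we use.

\begin{prop}\label{prop:flow}
The following statements hold.
\begin{enumerate}[label=\textup{(F\arabic*)},ref=F\arabic*]
\item\label{F1} A stable leaf and an unstable leaf meet in at most one point. If two distinct regular stable leaves both meet two distinct regular unstable leaves, then the four intersection points are the corners of a rectangle.
\item\label{F2} Points of $\OO$ corresponding to periodic orbits are dense. If such a point $u$ is nonsingular, then its unstable leaf is regular, and there is $p\in G$ that fixes $u$, preserves both halves of this leaf, contracts them to $u$, and satisfies $py>y$ for all $y\in\R$.
\item\label{F3} There is a compact set $Q_1\subset\OO$ such that every rectangle lies in a $G$--translate of $Q_1$.
\item\label{F4} For every compact $X\subset\OO$ and every $y_0\in\R$, there is $C$ such that $\diam_y(\alpha)\le C$ for all unstable arcs $\alpha\subset X$ and all $y\le y_0$, and also for all stable arcs $\alpha\subset X$ and all $y\ge y_0$.
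\end{enumerate}
\end{prop}

\begin{proof}
Statement (\ref{F1}) holds for every pseudo-Anosov flow (see \cite{BM25}). Since $M$ is atoroidal, $\Phi$ is transitive \cite{Mos92}. Hence its periodic orbits are dense, and it is orbit equivalent to a smooth pseudo-Anosov flow \cite[Section~5]{AT24}. In (\ref{F2}) we take for $p$ an element that translates the orbit $u$ forward by two periods. This orbit meets every leaf of $\tilde\F$, so $py>y$ for all $y$.

For the same reason, no element of $G$ translates two orbits in opposite directions. By a theorem of Fenley \cite{Fen16} (see also \cite[Section~4.3]{BM25}), this implies that $\Phi$ has no perfect fits. For such a flow on a hyperbolic manifold, every rectangle lies in a maximal one, and there are finitely many $G$--orbits of maximal rectangles. This is the basis of the Agol--Gu\'eritaud construction (see \cite[Section~4]{LMT23}), and it gives (\ref{F3}).

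For (\ref{F4}), cover $X$ by finitely many small rectangles. An unstable leaf meets each of them in at most one fiber, so it suffices to treat the unstable fibers $\alpha$ of one small rectangle. Lift the rectangle to a small transversal in $\tilde M$. The orbits through $\alpha$ stay uniformly close to each other in backward time. Thus, when $L_y$ lies below the transversal, they all pass through a ball of bounded radius centered on $L_y$. After moving the center into a fixed compact set by an element of $G$, we see that $\diam_y(\alpha)$ is bounded. The remaining values $y\le y_0$ lie in a compact interval. Stable arcs are treated symmetrically.
\end{proof}

Choose finitely many rectangles $R_i$ with connected union $Q$, and an interval $I=[-b,b]$, such that the translates of $K=Q\times I$ cover $\tilde M$. We call these translates \emph{tiles}. Fix a basepoint $o\in Q\times\{0\}$, and let $[y_n^-,y_n^+]$ be the interval of those $y$ with $d(o,L_y)\le n$.

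\begin{defn}\label{def:width}
A rectangle is \emph{$y$--narrow} if it has the form $gR_i$ with $g^{-1}y\le b$. For a rectangle $R$, let $w^+(R,y)$ be the least size of a family of $y$--narrow rectangles such that every regular stable leaf meeting $R$ meets a member of the family. Define $w^-(R,y)$ in the same way, using unstable leaves and the condition $g^{-1}y\ge -b$. Put
\[
W^\pm(n)=\max_i\, w^\pm(R_i,y_n^\pm).
\]
The \emph{width function} is $W=\max\{W^+,W^-\}$.
\end{defn}

If a tile $gK$ meets $L_y$, then all the rectangles $gR_i$ are $y$--narrow. In particular $w^+(R,y)$ is finite. It is non-decreasing in $y$, and $w^+(gR,gy)=w^+(R,y)$. Reversing the flow and the transverse orientation exchanges $w^+$ and $w^-$, so every statement about $w^+$ has a counterpart for $w^-$.

\section{Distortion of a leaf is determined by the width function}\label{sec:technical}

In this section we prove Theorem~\ref{technical}. The lower bound for $\Delta_L$ is proved in Subsection~\ref{sub:lower} and the upper bound in Subsection~\ref{sub:upper}.

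\subsection{Some preparation}

By the triangle inequality, for all $m,n\in\N$ and $g\in G$ we have
\begin{equation}\label{eq:shift}
gy_n^+\le y_{n+m}^+\qquad\text{if } d(o,go)\le m.
\end{equation}

For a rectangle $R$, let $\Sat(R)$ be the union of the stable leaves that meet $R$. If $B\subset R$ are rectangles, then there is $p\in G$ with
\begin{equation}\label{eq:copy}
\Sat(pR)\subset\Sat(B)\qquad\text{and}\qquad py>y\ \text{ for all } y.
\end{equation}
Indeed, take a periodic point $u$ in the interior of $B$. A high power of the element given by (\ref{F2}) maps the unstable fiber of $R$ through $u$ into $B$. It follows from \eqref{eq:shift} and \eqref{eq:copy} that there is $m=m(B,R)$ such that, for all $n$,
\begin{equation}\label{eq:sub}
w^+(B,y)\ge w^+(pR,y)=w^+(R,p^{-1}y)\ge w^+(R,y_n^+)\qquad\text{if } y\ge y^+_{n+m}.
\end{equation}

\subsection{Three lemmas on rectangles}

The first lemma says that projection along stable leaves is coarsely Lipschitz in every leaf of $\tilde\F$. It is similar in spirit to the ladder retraction of Mitra \cite{Mit98a}.

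\begin{lem}\label{lem:project}
There is a constant $C_0$ with the following property. Let $\alpha$ be an unstable arc and let $P$ be a $y$--narrow rectangle. Suppose that $u,v\in\alpha$ lie on regular stable leaves that meet $P$. Then every stable leaf through the subarc $[u,v]\subset\alpha$ meets $P$, and $\diam_y[u,v]\le C_0$.
\end{lem}

\begin{proof}
By translating we may assume that $P\subset Q$ and $y\le b$, and we may also assume $u\ne v$. Let $\alpha'$ be a regular unstable fiber of $P$. Then $\diam_y(\alpha')\le C$ by (\ref{F4}), and the stable leaves of $u$ and $v$ meet $\alpha'$. If $\alpha$ and $\alpha'$ lie in the same leaf, then $[u,v]\subset\alpha'$ by (\ref{F1}) and we are done. Otherwise (\ref{F1}) gives a rectangle $P'$ that has $[u,v]$ as one unstable side and a subarc of $\alpha'$ as the other. This proves the first assertion.

By (\ref{F3}), $P'\subset gQ_1$ for some $g$. If $g^{-1}y\le0$, then (\ref{F4}) applied to $Q_1$ gives $\diam_y[u,v]\le C$. If $g^{-1}y\ge0$, it shows that every regular stable fiber of $P'$ has $d_y$--diameter at most $C$. These fibers join a dense subset of $[u,v]$ to $\alpha'$, so $\diam_y[u,v]\le 3C$.
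\end{proof}

\begin{cor}\label{cor:diam}
Every regular unstable fiber of a rectangle $R$ is a union of at most $w^+(R,y)$ subarcs of $d_y$--diameter at most $C_0$. Moreover,
\[
\diam_y(R)\le C\bigl(w^+(R,y)+w^-(R,y)\bigr).
\]
\end{cor}

\begin{proof}
Let $\alpha$ be the fiber, and take a family realizing $w^+(R,y)$. For each member $P$, let $J_P$ be the set of points of $\alpha$ whose stable leaves are regular and meet $P$. By Lemma~\ref{lem:project}, the closure of $J_P$ is a subarc of diameter at most $C_0$. These finitely many subarcs cover a dense subset of $\alpha$, hence all of $\alpha$.

For a dense set of pairs of points of $R$, we can travel from one point to the other along a regular unstable fiber and then along a regular stable fiber. So the second assertion follows from the first and its counterpart for $w^-$.
\end{proof}

\begin{lem}\label{lem:growth}
The function $W$ is equivalent to an expanding function.
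\end{lem}

\begin{proof}
Let $R$ be one of the $R_i$. Choose a regular stable fiber $\ell$ that meets the interior of $R$, and rectangles $B_1,B_2\subset R\smallsetminus\ell$ on opposite sides of $\ell$. Take a family realizing $w^+(R,y)$, and define $\alpha$ and $J_P$ as in the previous proof. By Lemma~\ref{lem:project}, each $J_P$ is an interval in the linearly ordered set of points of $\alpha$ that lie on regular stable leaves. Among three intervals with a common point, one is contained in the union of the other two. By minimality, at most two of the $J_P$ contain the point $\ell\cap\alpha$. Each of the others lies on one side of $\ell$. Therefore
\[
w^+(B_1,y)+w^+(B_2,y)\le w^+(R,y)+2.
\]
By \eqref{eq:sub} and the symmetric argument for $w^-$, there is $m\ge1$ such that
\[
W(n+m)-2\ge 2\bigl(W(n)-2\bigr)\qquad\text{for all } n.
\]

It remains to find $n_0$ with $W(n_0)\ge3$, since $n\mapsto W(n_0+mn)-2$ is then expanding and equivalent to $W$. Let $u$ be a periodic point in the interior of $R$, let $p$ be as in (\ref{F2}), and now let $\alpha$ be the unstable fiber through $u$. The arcs $p^{-j}\alpha$ exhaust a properly embedded line, so
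\[
\diam_{p^j0}(\alpha)=\diam_0(p^{-j}\alpha)\longrightarrow\infty .
\]
By Corollary~\ref{cor:diam}, $w^+(R,\cdot)$ is unbounded. Since $y_n^+\to\infty$, so is $W$.
\end{proof}

By definition, a leaf $L_y$ with $0\le y\le y_n^+$ comes within distance $n$ of $o$. The third lemma shows that it comes comparably close to $o$ over any prescribed band of stable leaves.

\begin{lem}\label{lem:access}
For every rectangle $R$ there is $C$ such that
\[
d\bigl(o,\Sat(R)\times\{y\}\bigr)\le Cn+C\qquad\text{whenever } 0\le y\le y_n^+.
\]
\end{lem}

\begin{proof}
Let $\mu_R(y)$ be the supremum of $d(o,\Sat(R)\times\{y'\})$ over $0\le y'\le y$, and put $\mu_R(y)=0$ for $y<0$. This function is finite and non-decreasing. For each $g\in G$ we have
\begin{equation}\label{eq:mu}
\mu_{gR}(gy)\le\mu_R(y)+C(g,R)\qquad\text{for all } y.
\end{equation}
Indeed, let $0\le y'\le gy$. Then
\[
d\bigl(o,\Sat(gR)\times\{y'\}\bigr)\le d(o,go)+d\bigl(o,\Sat(R)\times\{g^{-1}y'\}\bigr).
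\]
The last term is at most $\mu_R(y)$ if $g^{-1}y'\ge0$. Otherwise it is bounded, because $g^{-1}y'$ lies in the compact interval $[g^{-1}0,0]$.

\smallskip
{\bf Claim:} For any two rectangles $R$ and $R'$, the difference $\mu_R-\mu_{R'}$ is bounded.
\smallskip

Suppose first that $R'\subset R$, and take $p$ as in \eqref{eq:copy} with $B=R'$. Using \eqref{eq:mu} and $p^{-1}y<y$, we get
\[
\mu_R(y)\le\mu_{R'}(y)\le\mu_{pR}(y)\le\mu_R(p^{-1}y)+C\le\mu_R(y)+C.
\]
Two rectangles whose interiors meet contain a common rectangle, so the claim holds for them as well. Since the set of nonsingular points is connected, any two rectangles are joined by a finite chain of such pairs. This proves the claim.

By the claim and \eqref{eq:mu}, there is $C$ such that $\mu_R(gy)\le\mu_R(y)+C$ for all $y$ and all $g$ in a finite symmetric generating set of $G$. A point of $L_{y_n^+}$ within distance $n$ of $o$ lies in a tile $gK$, where $g$ has word length at most $Cn+C$. Then $y_n^+\le gb$, and hence $\mu_R(y_n^+)\le\mu_R(b)+Cn+C$.
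\end{proof}

\subsection{Lower bound of leaf distortion}\label{sub:lower}

\begin{proof}[Proof of Theorem~\ref{technical}, lower bound part]
Let $L$ be a leaf of $\tilde\F$. We first show that for each $n$ some translate $L_y$ of $L$ satisfies
\begin{equation}\label{eq:translate}
y_n^+\le y\le y^+_{n+C}.
\end{equation}
Fix an element $p$ as in (\ref{F2}). It acts freely on $\R$, so $L$ has a translate $L_{y'}$ with $b\le y'\le pb$. As in the previous proof, there is $g$ with $y_n^+\le gb$ and $d(o,go)\le n+\diam K$. Since $pb\le y_C^+$ for some $C$, the point $y=gy'$ satisfies \eqref{eq:translate} by \eqref{eq:shift}.

Let $R$ be one of the $R_i$. Choose three disjoint subrectangles $B_-$, $B_0$, $B_+$ of $R$, each a union of stable fibers of $R$, with $B_0$ in the middle. By \eqref{eq:sub} and \eqref{eq:translate}, there is a translate $L_y$ of $L$ with
\[
0\le y\le y^+_{n+C}\qquad\text{and}\qquad w^+(B_0,y)\ge w^+(R,y_n^+).
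\]
Lemma~\ref{lem:access} gives points $x_\pm\in\Sat(B_\pm)\times\{y\}$ with $d(x_-,x_+)\le Cn+C$. They are joined by a path in $L_y$ of length at most $\Delta_L(Cn+C)$. This path meets at most $C\Delta_L(Cn+C)+C$ tiles, so its projection to $\OO$ is covered by at most $C\Delta_L(Cn+C)+C$ rectangles that are $y$--narrow.

Every regular stable leaf that meets $B_0$ separates $\Sat(B_-)$ from $\Sat(B_+)$, and therefore meets the projected path. It follows that
\[
w^+(R,y_n^+)\le w^+(B_0,y)\le C\Delta_L(Cn+C)+C.
\]
The same argument applies to $w^-$, so $W\preceq\Delta_L$. No constant depends on $L$.
\end{proof}

\subsection{Upper bound of leaf distortion}\label{sub:upper}

\begin{proof}[Proof of Theorem~\ref{technical}, upper bound part]
Let $x,x'\in L_y$ with $d(x,x')\le n$. A geodesic of $\tilde M$ from $x$ to $x'$ meets at most $C(n+1)$ tiles. For each such tile $gK$ we have $d(go,L_y)\le n+C$, which means that $g^{-1}y\in[y^-_{n+C},y^+_{n+C}]$. Since $Q$ is connected, Corollary~\ref{cor:diam} and the monotonicity of $w^\pm$ give
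\[
\diam_y(gQ)=\diam_{g^{-1}y}(Q)\le C\,W(n+C).
\]
These closed sets $gQ$ cover the projection of the geodesic to $\OO$, which is connected. Hence
\[
\Delta_{L_y}(n)\le C(n+1)\,W(n+C).
\]
An expanding function $f$ satisfies $(n+1)f(n)\le f(2n)$. So Lemma~\ref{lem:growth} yields $\Delta_{L_y}\preceq W$, with constants independent of $y$.
\end{proof}

\section{Foliations with prescribed leaf distortion}\label{sec:examples}

In this section we prove Theorems~\ref{realization} and~\ref{general}. Let
\[
\Gamma=\langle\, a,t,s,c \mid [a,t]=[t,s]=[s,c]=1\,\rangle,
\]
and define $\chi\colon\Gamma\to\Z$ by $\chi(a)=1$, $\chi(t)=\chi(s)=2$ and $\chi(c)=0$.

\subsection{A homomorphism to $\Gamma$}\label{sub:hom}

\begin{prop}\label{prop:hom}
Every closed hyperbolic $3$--manifold has an orientable finite cover $M$ with the following properties. The manifold $M$ is the mapping torus of a pseudo-Anosov homeomorphism of a closed connected surface, with associated epimorphism $\omega\colon\pi_1(M)\to\Z$, and there is a homomorphism $q\colon\pi_1(M)\to\Gamma$ such that:
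\begin{enumerate}
\item $\chi\circ q=\omega$;
\item $q(\gamma)=c^{-1}a$ for an element $\gamma$ whose conjugacy class is represented by a closed orbit of the suspension flow;
\item the image of $q$ contains a conjugate of a positive power of $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with the cover given by Theorem~\ref{thm:special}. Let $\omega$ be the class of its fibration, and let $\gamma$ represent a closed orbit of the pseudo-Anosov suspension flow. We will pass to finite covers several times. We always denote the current cover by $M$ and its fundamental group by $G$, we lift the flow, and we restrict cohomology classes without renaming them. We will also replace $\gamma$ by positive powers.

\smallskip
{\bf Step I: A surface that $\gamma$ crosses once.}
By Theorem~\ref{thm:KM}, there is a closed orientable quasi-Fuchsian surface subgroup $E$ whose limit circle separates the two fixed points of $\gamma$. In particular $\langle\gamma\rangle\cap E=\{1\}$. By separability and Scott's criterion \cite{Sco78}, after passing to a cover and to a power of $\gamma$ we have $E=\pi_1(\Sigma)$ for an embedded two-sided surface $\Sigma\subset M$.

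Let $e$ be the edge with stabilizer $E$ in the tree dual to $\Sigma$. For large $j$, the edges $\gamma^je$ and $\gamma^{-j}e$ lie on opposite sides of $e$. So $\gamma$ acts hyperbolically on the tree, and its axis contains $e$. Let $e,g_1e,\dots,g_le$ be the edges of a fundamental segment of the axis. No $g_i$ lies in the separable set $\langle\gamma\rangle E$, so there is a finite index normal subgroup $G_0$ such that no $g_i$ lies in $\langle\gamma\rangle G_0E$. Pass to the cover corresponding to $\langle\gamma\rangle G_0$, and replace $\Sigma$ and $E$ by the elevation corresponding to $e$ and its fundamental group. None of the edges $g_ie$ corresponds to this elevation. Hence $\gamma$ is now represented by a loop that crosses $\Sigma$ exactly once. Let $\eta\colon G\to\Z$ be the class dual to $\Sigma$, with $\eta(\gamma)=1$. Note that $\eta(E)=0$.

\smallskip
{\bf Step II: Two surfaces and a cohomology class.}
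By Theorem~\ref{thm:gitik} and residual finiteness, there are $m\ge1$ and a finite index subgroup $E_0<E$ such that $\langle\gamma^m,E_0\rangle=\langle\gamma^m\rangle*E_0$ is quasiconvex. So is its subgroup of index two
\[
H=\langle\gamma^{2m}\rangle*E_0*\gamma^mE_0\gamma^{-m}.
\]
Pass to a finite index subgroup that retracts onto $H$. Since $\eta(H)\subset2m\Z$, we may assume that $\eta$ is divisible by $2m$ on this subgroup. Then the $2m$ points at which the lifted loop $\gamma^{2m}$ crosses the preimage of $\Sigma$ lie on distinct components. Let $\Sigma_1$ and $\Sigma_2$ be the components corresponding to $e$ and $\gamma^me$. Their fundamental groups contain $E_0$ and $\gamma^mE_0\gamma^{-m}$, respectively, with finite index.

Compose the retraction with the homomorphism $H\to\Z$ that vanishes on the first two free factors and equals $\omega$ on the third. Call the result $\beta$, and replace $\gamma$ by $\gamma^{2m}$. Then $\gamma$ crosses each of the disjoint surfaces $\Sigma_1$ and $\Sigma_2$ exactly once, and
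\[
\beta(\gamma)=0,\qquad \beta|_{\Sigma_1}=0,\qquad \beta|_{\Sigma_2}=\omega|_{\Sigma_2}.
\]
Let $\zeta_a$ and $\zeta_c$ be the classes dual to $\Sigma_1$ and $\Sigma_2$, with signs chosen so that $\zeta_a(\gamma)=1$ and $\zeta_c(\gamma)=-1$. Both classes vanish on both surfaces.

\smallskip
{\bf Step III: The homomorphism.}
Let $n=\omega(\gamma)>0$. Pass to the finite index subgroup on which $\beta$ and $\omega-n\zeta_a$ are both divisible by $2n$. It contains $\gamma$. Replace $\Sigma_1$ and $\Sigma_2$ by their full preimages, and let $U_1$ and $U_2$ be disjoint closed collars of these. The classes
\[
\zeta_s=\frac{\beta}{2n},\qquad \zeta_t=\frac{\omega-n\zeta_a-\beta}{2n}
\]
are now integral, and both vanish on $\gamma$. Moreover $\zeta_s|_{U_1}=0$, $\zeta_t|_{U_2}=0$, and
\begin{equation}\label{eq:omega}
\omega/n=\zeta_a+2\zeta_t+2\zeta_s.
\end{equation}
Thus $\omega/n$ is integral and takes the value $1$ on $\gamma$. It is therefore the class of the induced fibration with connected fiber, whose suspension flow is the lifted flow with time rescaled. From now on we call this class $\omega$.

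Represent $\zeta_a,\zeta_t,\zeta_s,\zeta_c$ by maps $f_a,f_t,f_s,f_c\colon M\to\R/\Z$. We take $f_a$ and $f_c$ to be the collar coordinates on $U_1$ and $U_2$ respectively, extended by $0$. By the homotopy extension property we may take $f_s=0$ on $U_1$ and $f_t=0$ on $U_2$. The map $(f_a,f_t,f_s,f_c)$ to the $4$--torus sends $U_1$ into the $(a,t)$ coordinate torus, $U_2$ into the $(s,c)$ torus, and the rest of $M$ into the $(t,s)$ torus. The union of these three tori has fundamental group $\Gamma$. We obtain $q\colon G\to\Gamma$, and (1) follows from \eqref{eq:omega}.

The loop $\gamma$ passes once through each of $U_1$ and $U_2$. So $q(\gamma)$ is conjugate to $c^{-1}vav'$ for some $v,v'\in\langle t,s\rangle$, and $v'=v^{-1}$ because $\zeta_t(\gamma)=\zeta_s(\gamma)=0$. Since $v$ commutes with $t$, there is an automorphism of $\Gamma$ that sends $a$ to $v^{-1}av$ and fixes $t$, $s$ and $c$. It preserves $\chi$. After composing $q$ with this automorphism and with an inner automorphism, we get (2).

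A component of $\Sigma_1$ is a closed quasi-Fuchsian surface, so its group is not contained in the fiber group. Hence it carries a loop on which $\omega$ is positive. The maps $f_a$, $f_s$ and $f_c$ are constant on this loop, which gives (3).
\end{proof}

\subsection{A family of actions on the line}\label{sub:actions}

Let $\bar\rho$ be the action of $\Gamma$ on $\R$ given by $\bar\rho(g)y=y+\chi(g)$. We topologize smooth actions by $C^\infty$ convergence of the generators on compact sets, and we give $[0,1]^\N$ the product topology.

\begin{lem}\label{lem:actions}
Let $\mathcal U$ be a neighborhood of $\bar\rho$ and let $\delta>0$. For every sufficiently large integer $r$, there are actions $\rho_\tau\colon\Gamma\to\Diff_+^\infty(\R)$, indexed by $\tau\in[0,1]^\N$, with the following properties. Here $r_j=2^jr$.
\begin{enumerate}
\item Each $\rho_\tau$ lies in $\mathcal U$, and $\rho_\tau(g)y$ is continuous in $(\tau,y)$ for each $g$.
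\item We have $\rho_\tau(t)y=y+2$, and each generator moves each point by at most $2$.
\item If $g\in\{a,t,s,c\}^{\pm1}$ and $|\rho_\tau(g)y-\bar\rho(g)y|>\delta$, then $y\in[1.1\,r_j,\,1.9\,r_j]$ for some $j$ with $\tau_j\ne0$.
\item If $\tau_j=1$, then $\rho_\tau(c^{-1}a)$ has a fixed point in $[r_j,r_{j+1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\sigma(y)=e^{1/(2-y)}-e^{1/y}$ is an increasing diffeomorphism from $(0,2)$ to $\R$. The vector field $\sigma'(y)^{-1}\partial_y$ extends to a smooth $2$--periodic vector field on $\R$ that vanishes to infinite order on $2\Z$. Let $\xi^x$ be its flow. For a small $\epsilon>0$, let three of the generators act by
\[
a(y)=y+1,\qquad t(y)=y+2,\qquad s(y)=\xi^{-\epsilon}(y)+2.
\]
Then $t$ commutes with $a$ and with $s$. We fix $\epsilon$ so small that $s$ is as close to $t$ as $\mathcal U$ requires, and $\xi^{\pm\epsilon}$ moves each point by at most $\delta$.

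Give a point $y\in(2k,2k+2)$ the coordinates $(k,v)$, where
\[
v=v(y)=\sigma(y-2k)+\epsilon k.
\]
In these coordinates $\xi^x(k,v)=(k,v+x)$ and $s(k,v)=(k+1,v)$. Choose a smooth function $\psi\colon\R\to[0,1]$ that is supported in $[1.2,1.8]$ and equals $1$ on $[1.4,1.6]$. Put
\[
\Theta=\sigma(3/2)-\sigma(1/2),\qquad
\theta_\tau(v)=\Theta\sum_{j\ge0}\tau_j\,\psi\Bigl(\frac{2v}{\epsilon r_j}\Bigr).
\]
The summands have disjoint supports. So $0\le\theta_\tau\le\Theta$, and $|\theta_\tau'|\le1/2$ when $r$ is large. Let $c$ fix $2\Z$ pointwise and act elsewhere by
\[
c(k,v)=\bigl(k,\,v+\theta_\tau(v)\bigr),\qquad\text{that is,}\qquad c(y)=\xi^{\theta_\tau(v(y))}(y).
\]
This is an increasing homeomorphism that commutes with $s$. We have thus defined an action $\rho_\tau$, and it satisfies (2).

We next check that $c$ is smooth. It restricts to a diffeomorphism of each interval $(2k,2k+2)$, and it is the identity near the left endpoint. Near the right endpoint, $\log v(y)$ is the sum of $1/(2k+2-y)$ and a function that is smooth up to the endpoint. Each derivative of $x\mapsto\theta_\tau(e^x)$ is bounded independently of $\tau$ and $r$. Hence each derivative of $y\mapsto\theta_\tau(v(y))$ is bounded by a constant times a power of $1/(2k+2-y)$. On the other hand, the smooth function $(x,y)\mapsto\xi^x(y)-y$ vanishes with all of its partial derivatives along $y=2k+2$. By the chain rule, for all $i,l\ge0$ we have
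\[
\bigl|(c-\mathrm{id})^{(i)}(y)\bigr|\le C_{i,l,k}\,(2k+2-y)^l
\]
near the right endpoint, with constants independent of $\tau$ and $r$. So $c$ is a $C^\infty$ diffeomorphism of $\R$. As $r\to\infty$, the support of $c$ in $[2k,2k+2]$ shrinks to the right endpoint. The same estimate therefore shows that $c\to\mathrm{id}$ in $C^\infty$ on compact sets, uniformly in $\tau$. Continuity of $c(y)$ in $(\tau,y)$ is clear for $y\notin2\Z$, and at points of $2\Z$ it follows from $y\le c(y)\le\xi^\Theta(y)$. It passes to inverses and products, which proves (1).

For (3) we only need to consider $c^{\pm1}$. There is $V$ such that $\xi^\Theta$ moves $y\in(2k,2k+2)$ by at most $\delta$ whenever $|\sigma(y-2k)|>V$. Suppose that $c$ moves $y$ by more than $\delta$. Then $|\sigma(y-2k)|\le V$, and $2v(y)/\epsilon\in[1.2\,r_j,1.8\,r_j]$ for some $j$ with $\tau_j\ne0$. Since $|2k-2v(y)/\epsilon|\le2V/\epsilon$, the whole interval $[2k,2k+2]$ lies in $[1.1\,r_j,1.9\,r_j]$ when $r$ is large. As $c$ preserves $[2k,2k+2]$, this also handles $c^{-1}$.

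Finally, suppose that $\tau_j=1$. Choose $k$ with $|2k-1.5\,r_j|\le1$, and let $y=2k+1/2$. When $r$ is large we have $2v(y)/\epsilon\in[1.4\,r_j,1.6\,r_j]$, so $\theta_\tau(v(y))=\Theta$. Hence $c(y)=2k+3/2=a(y)$, which proves (4).
\end{proof}

\subsection{From actions to foliations}\label{sub:fol}

Let $M$, $\omega$, $q$ and $\gamma$ be given by Proposition~\ref{prop:hom}, and let $G=\pi_1(M)$. By a theorem of Gerber and Katok \cite{GK82}, every pseudo-Anosov homeomorphism is topologically conjugate to a $C^\infty$ diffeomorphism. So we may assume that the fibration and the suspension flow $\Phi$ are smooth.

The orbit space $\OO$ of $\Phi$ is the universal cover of the fiber. We use the suspension coordinates $(u,z)$ on $\tilde M$, where $u\in\OO$ and $z$ is the flow time, so that
\[
g(u,z)=(gu,\,z+\omega(g)).
\]
Let $\lambda>1$ be the stretch factor of the monodromy. In the singular flat metric on $\OO$, an element $g$ multiplies unstable lengths by $\lambda^{-\omega(g)}$ and stable lengths by $\lambda^{\omega(g)}$. In particular, it preserves the flat area. We have $\omega(\gamma)=\chi(c^{-1}a)=1$, and $\gamma$ fixes a point $u_*\in\OO$.

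Choose finitely many rectangles $R_i$ whose union $Q$ is connected, contains $u_*$, and maps onto the fiber. Let $Q'$ be the closed flat neighborhood of $Q$ whose radius is $1$ plus the largest flat diameter of an $R_i$. The set
\[
\A=\{\,g\in G\mid\omega(g)=1,\ gQ\cap Q\ne\varnothing\,\}
\]
is finite. We have $Q\subset\A Q$ and $Q\subset\A^{-1}Q$, so by induction
\begin{equation}\label{eq:cover}
Q\subset\A^mQ\qquad\text{and}\qquad Q\subset\A^{-m}Q\qquad\text{for all } m\in\N.
\end{equation}

An action close to $\bar\rho$ gives a foliation close to the fibration. This is an instance of the Ehresmann--Thurston principle, and we give the construction explicitly. Fix a smooth compactly supported function $\nu\ge0$ on $\tilde M$ that is positive somewhere on each $G$--orbit. For an action $\rho\colon\Gamma\to\Diff^\infty_+(\R)$ and $x\in\tilde M$, let $D(x)$ be the solution $y$ of
\[
\sum_{g\in G}\nu(gx)\,\bigl(\rho(q(g))y-z(gx)\bigr)=0.
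\]
The sum is locally finite in $x$, and as a function of $y$ it is an increasing diffeomorphism of $\R$. So $D$ is well defined and smooth. Reindexing the sum gives $D(gx)=\rho(q(g))D(x)$. For $\rho=\bar\rho$ we get $D=z$, because $\chi\circ q=\omega$. By the implicit function theorem, $D$ converges to $z$ in $C^\infty$ on compact sets as $\rho\to\bar\rho$. Hence, for all $\rho$ in a small enough neighborhood $\mathcal U$ of $\bar\rho$,
\begin{equation}\label{eq:D}
\partial D/\partial z>0\ \text{ on }\tilde M,\qquad |D-z|<\tfrac12\ \text{ on } Q'\times[-1,1].
\end{equation}
Here the first inequality extends from $Q\times[0,1]$ to $\tilde M$ by equivariance. The components of the level sets of $D$ then descend to a smooth transversely oriented foliation of $M$, transverse to $\Phi$. By shrinking $\mathcal U$ we make its tangent plane field as $C^\infty$--close to that of the fibration as we wish.

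Let $\ell$ be an upper bound for the word lengths of the elements of $q(\A)$. Apply Lemma~\ref{lem:actions} with this $\mathcal U$, with $\delta=1/(2\ell)$, and with $r>20\ell$. We obtain maps $D_\tau$ and foliations $\F_\tau$, and $D_\tau(x)$ is continuous in $(\tau,x)$. When $\tau$ is understood, we write $gy$ for $\rho_\tau(q(g))y$. We claim that
\begin{equation}\label{eq:safe}
g^{-1}y\le y-\tfrac12\qquad\text{for all } g\in\A \text{ and all } y\notin\bigcup_{\tau_j\ne0}(r_j,r_{j+1}).
\end{equation}
Indeed, apply the letters of $q(g)^{-1}$ to $y$ one at a time. The point stays within $2\ell<r/10$ of $y$, so it avoids the intervals in Lemma~\ref{lem:actions}(3). Therefore $g^{-1}y$ differs from $y-1$ by at most $\ell\delta=1/2$.

Let $u\in Q$ and $m\in\N$. By \eqref{eq:cover} we can write $(u,-m)=g^{-1}(u',0)$ with $g\in\A^m$ and $u'\in Q$. So \eqref{eq:D} and \eqref{eq:safe} give
\begin{equation}\label{eq:back}
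D_\tau(u,-m)\le(1-m)/2.
\end{equation}
By equivariance, $D_\tau$ tends to $-\infty$ in backward time along every orbit. It need not tend to $+\infty$ in forward time. Define the \emph{height} $h_y(u)\in(-\infty,\infty]$ by
\[
h_y(u)=\sup\{\,z\mid D_\tau(u,z)<y\,\}.
\]
The conditions $h_y(u)>z$ and $h_y(u)<z$ are equivalent to $D_\tau(u,z)<y$ and $D_\tau(u,z)>y$, respectively. Hence $h_y(u)$ is continuous in $(\tau,y,u)$. It satisfies $h_{gy}(gu)=h_y(u)+\omega(g)$. The quantity that we will prescribe is
\[
\Lambda_\tau(y)=\int_Q\lambda^{h_y(u)}\,du\ \in(0,\infty],
\]
where $du$ is the flat area. It is non-decreasing in $y$.

\begin{lem}\label{lem:Lambda}
Let $\kappa=(\lambda|\A|)^2$. Then the following statements hold.
\begin{enumerate}
\item $\Lambda_\tau(y)<\infty$ if and only if $h_y$ is finite on $Q$. For each $y$, the function $\tau\mapsto1/\Lambda_\tau(y)\in[0,\infty)$ is continuous.
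\item If $\tau_j=1$, then $\Lambda_\tau(r_{j+1})=\infty$.
\item If $\tau_j=0$, then $\Lambda_\tau(r_{j+1})\le\kappa^{r_j}\Lambda_\tau(r_j)$.
\item $\Lambda_\tau(r_0)\le\kappa^{r_0}\lambda\area(Q)$ for all $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $h_y$ is finite on $Q$. Then it is uniformly bounded on $Q$ for all nearby parameters, so $\Lambda_\tau(y)$ is finite and continuous at $\tau$.

Suppose instead that $h_y(u)=\infty$ for some $u\in R_i$. Let $u'\in R_i$ be a point whose unstable flat coordinate differs from that of $u$ by $x\in(0,1]$. Choose $n\in\N$ with $\lambda^{-n-1}<x\le\lambda^{-n}$, and $g\in G$ with $\omega(g)=-n$ and $gu\in Q$. The element $g$ multiplies unstable lengths by $\lambda^n$ and does not increase stable lengths, so $gu'\in Q'$. By \eqref{eq:D} we have $D_\tau(gu',-1)<D_\tau(gu,0)$. Applying $g^{-1}$ gives
\[
D_\tau(u',n-1)<D_\tau(u,n)<y.
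\]
Thus $\lambda^{h_y(u')}\ge\lambda^{n-1}\ge\lambda^{-2}/x$. Since $1/x$ is not integrable on $R_i$, we get $\Lambda_\tau(y)=\infty$. Continuity of the reciprocal at such a parameter follows from Fatou's lemma.

(2) By Lemma~\ref{lem:actions}(4), $\gamma$ fixes a point $y_*\in[r_j,r_{j+1}]$. Since $D_\tau(u_*,0)<y_*$, we have $D_\tau(u_*,n)=\gamma^nD_\tau(u_*,0)<y_*$ for all $n$. So $h_{r_{j+1}}(u_*)=\infty$, and (1) applies.

(3) By \eqref{eq:cover}, the equivariance of the height and the invariance of the area,
\begin{equation}\label{eq:renew}
\Lambda_\tau(y)\le\lambda^m\sum_{g\in\A^m}\Lambda_\tau(g^{-1}y).
\end{equation}
Suppose that $\tau_j=0$. By \eqref{eq:safe}, each element of $\A^{-1}$ lowers every point of $[r_j,r_{j+1}]$ by at least $1/2$. In particular it maps $(-\infty,r_j]$ into itself. Hence $g^{-1}r_{j+1}\le r_j$ for all $g\in\A^{2r_j}$, and (3) follows from \eqref{eq:renew} with $m=2r_j$.

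(4) The same argument on $[0,r_0]$ gives $\Lambda_\tau(r_0)\le\kappa^{r_0}\Lambda_\tau(0)$, and $h_0<1$ on $Q$ by \eqref{eq:D}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{realization}]
We keep the notation of Subsection~\ref{sub:fol}. Let $f$ be an expanding function. Choose an integer $m_0$ with $2^{m_0}>\kappa$, and put $A_j=Af(m_0r_j)$, where the constant $A$ is so large that $A_0\ge\kappa^{r_0}\lambda\area(Q)$. Since $f$ is expanding,
\begin{equation}\label{eq:A}
A_{j+1}\ge2^{m_0r_j}A_j>\kappa^{r_j}A_j.
\end{equation}

\smallskip
{\bf Step I: Choosing the parameters.}
We argue as in the Poincar\'e--Miranda theorem. Let $\pi\colon\R\to[0,1]$ be the nearest point projection, and define $\Psi\colon[0,1]^\N\to[0,1]^\N$ by
\[
\Psi(\tau)_j=\pi\Bigl(\tau_j+\frac1{\Lambda_\tau(r_{j+1})}-\frac1{A_{j+1}}\Bigr).
\]
This map is continuous by Lemma~\ref{lem:Lambda}(1). By the Schauder fixed point theorem it has a fixed point $\tau$, which we use from now on. We claim that
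\begin{equation}\label{eq:exact}
\Lambda_\tau(r_{j+1})=A_{j+1}\qquad\text{for all } j\ge0.
\end{equation}
We proceed by induction on $j$. We have $\Lambda_\tau(r_j)\le A_j$, by Lemma~\ref{lem:Lambda}(4) if $j=0$ and by the inductive hypothesis otherwise. If $\tau_j=1$, then $\Psi(\tau)_j<1$ by Lemma~\ref{lem:Lambda}(2), which is impossible. If $\tau_j=0$, then Lemma~\ref{lem:Lambda}(3) and \eqref{eq:A} give $\Lambda_\tau(r_{j+1})<A_{j+1}$, so $\Psi(\tau)_j>0$, which is also impossible. Hence $0<\tau_j<1$, and the equation $\Psi(\tau)_j=\tau_j$ is exactly \eqref{eq:exact}.

Since $\Lambda_\tau$ is non-decreasing and $r_{j+1}=2r_j$, it follows that $\Lambda_\tau$ is finite everywhere and that $\Lambda_\tau\sim f$.

\smallskip
{\bf Step II: The foliation $\F=\F_\tau$ is $\R$--covered.}
By Lemma~\ref{lem:Lambda}(1), all the functions $h_y$ are finite on $Q$, and hence on $\OO$ by equivariance. So $(u,z)\mapsto(u,D_\tau(u,z))$ is an equivariant diffeomorphism from $\tilde M$ to $\OO\times\R$ that takes the leaves of $\tilde\F$ to the planes $\OO\times\{y\}$. Thus $\F$ is $\R$--covered and $\Phi$ is regulating. It is taut, because a closed orbit of $\Phi$ meets every leaf. We are now in the setting of Section~\ref{sec:width}, with the same rectangles $R_i$. By \eqref{eq:D} we may take $I=[-2,2]$.

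By Lemma~\ref{lem:actions}(2), each generator of $G$ moves the points of $\R$ by a bounded amount. Hence $|y_n^\pm|\le Cn+C$. By Proposition~\ref{prop:hom}(3), there is $g\in G$ such that $q(g)$ is conjugate to a positive power of $t$. The conjugating element also moves points by a bounded amount, so $g^j0\ge2j-C$ for all $j\ge0$. The leaf $L_{g^j0}$ contains $g^jo$, and we conclude that
\begin{equation}\label{eq:linear}
n/C-C\le y_n^+\le Cn+C,\qquad y_n^-\ge-Cn-C.
\end{equation}

\smallskip
{\bf Step III: Computing the width function.}
For an unstable arc $\alpha$, let $|\alpha|_y$ be the integral of $\lambda^{h_y}$ over $\alpha$ with respect to flat length. Then $|g\alpha|_{gy}=|\alpha|_y$ for all $g\in G$. We claim that, for every regular unstable fiber $\alpha$ of $R_i$ and every $y$,
\begin{equation}\label{eq:compare}
|\alpha|_y\le C\,w^+(R_i,y)\qquad\text{and}\qquad w^+(R_i,y)\le C\bigl(1+|\alpha|_y\bigr).
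\end{equation}

Let $\alpha'$ be any unstable arc. After translating the pair $(\alpha',y)$, we may assume that $\alpha'$ meets $Q$ and that $y\in I$. If $\diam_y(\alpha')\le C_0$, then $\alpha'$ lies in a fixed compact subset of $\OO$. Its flat length is bounded because it is a flat geodesic, and $h_y$ is bounded on it, so $|\alpha'|_y\le C$. Together with Corollary~\ref{cor:diam}, this gives the first inequality.

The functions $h_y$ with $y\in I$ are uniformly bounded on $Q'$. So there is $\epsilon_0>0$ such that $|\alpha'|_y\le\epsilon_0$ forces $\alpha'\subset Q'$. It follows that an unstable arc with $|\alpha'|_y\le\epsilon_0$ is covered by a bounded number of $y$--narrow rectangles. Cutting $\alpha$ into at most $1+|\alpha|_y/\epsilon_0$ such arcs gives the second inequality.

Integrating \eqref{eq:compare} over the unstable fibers of the rectangles $R_i$, we get
\[
\Lambda_\tau(y)/C\le\max_i\,w^+(R_i,y)\le C\bigl(1+\Lambda_\tau(y)\bigr).
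\]
By \eqref{eq:linear}, this means that $W^+\sim\Lambda_\tau\sim f$.

The symmetric argument bounds $w^-(R_i,y)$ in terms of the integral of $\lambda^{-h_y}$ over a stable fiber of $R_i$. By \eqref{eq:back}, we have $h_y\ge-2|y|-2$ on $Q$ for all $y\le0$. So \eqref{eq:linear} gives $W^-(n)\le C\lambda^{Cn}$, and hence $W^-\preceq f$. Therefore $W\sim f$, and Theorem~\ref{technical} shows that $\Delta_L\sim f$ for every leaf $L$ of $\tilde\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Every expanding function is realized, by Theorem~\ref{realization}. Conversely, let $\F$ be an $\R$--covered foliation of a closed hyperbolic $3$--manifold $M$. Passing to a finite cover changes neither $\tilde M$ nor $\tilde\F$, so we may assume that $M$ is orientable and that $\F$ is transversely oriented. By Theorems~\ref{thm:CF} and~\ref{technical}, the distortion of each leaf is equivalent to an expanding function.
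\end{proof}

\begin{rem}
In our examples, every element of $\pi_1(M)$ moves the points of the leaf space by a bounded amount, and so changes distances in the leaf space only by a bounded additive error. Hence this property of the action on the leaf space imposes no upper bound on the distortion of the leaves.
\end{rem}

\begin{thebibliography}{Mit98b}

\bibitem[Ago13]{Agol13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[AT24]{AT24} I.~Agol and C.~C.~Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. \textbf{24} (2024).

\bibitem[BM25]{BM25} T.~Barthelm\'e and K.~Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem[BW12]{BW12} N.~Bergeron and D.~T.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. \textbf{134} (2012), 843--859.

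\bibitem[Cal99]{Cal99} D.~Calegari, \emph{$\R$--covered foliations of hyperbolic $3$--manifolds}, Geom. Topol. \textbf{3} (1999), 137--153.

\bibitem[Cal00]{Cal00} D.~Calegari, \emph{The geometry of $\R$--covered foliations}, Geom. Topol. \textbf{4} (2000), 457--515.

\bibitem[Cal02]{Cal02} D.~Calegari, \emph{Distortion of leaves in product foliations}, Topology Appl. \textbf{124} (2002); arXiv:math/0002196.

\bibitem[Fen02]{Fen02} S.~R.~Fenley, \emph{Foliations, topology and geometry of $3$--manifolds: $\R$--covered foliations and transverse pseudo-Anosov flows}, Comment. Math. Helv. \textbf{77} (2002), 415--490.

\bibitem[Fen16]{Fen16} S.~R.~Fenley, \emph{Quasigeodesic pseudo-Anosov flows in hyperbolic $3$--manifolds and connections with large scale geometry}, Adv. Math. \textbf{303} (2016), 192--278.

\bibitem[FM01]{FM01} S.~R.~Fenley and L.~Mosher, \emph{Quasigeodesic flows in hyperbolic $3$--manifolds}, Topology \textbf{40} (2001), 503--537.

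\bibitem[GK82]{GK82} M.~Gerber and A.~Katok, \emph{Smooth models of Thurston's pseudo-Anosov maps}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 173--204.

\bibitem[Git99]{Git99} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999), 65--72.

\bibitem[HW08]{HW08} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[KM12]{KM12} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. (2) \textbf{175} (2012), 1127--1190.

\bibitem[LMT23]{LMT23} M.~P.~Landry, Y.~N.~Minsky and S.~J.~Taylor, \emph{Flows, growth rates, and the veering polynomial}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 3026--3107.

\bibitem[Min06]{Min06} A.~Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra \textbf{304} (2006), 1090--1100.

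\bibitem[Mit98a]{Mit98a} M.~Mitra, \emph{Cannon--Thurston maps for hyperbolic group extensions}, Topology \textbf{37} (1998), 527--538.

\bibitem[Mit98b]{Mit98b} M.~Mitra, \emph{Coarse extrinsic geometry: a survey}, Geom. Topol. Monogr. \textbf{1} (1998), 341--364.

\bibitem[Mos92]{Mos92} L.~Mosher, \emph{Dynamical systems and the homology norm of a $3$--manifold, I: efficient intersection of surfaces and flows}, Duke Math. J. \textbf{65} (1992), 449--500.

\bibitem[Ngu19]{Ngu19} H.~T.~Nguyen, \emph{Distortion of surfaces in $3$--manifolds}, J. Topol. \textbf{12} (2019), 1115--1145.

\bibitem[Sco78]{Sco78} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978), 555--565.

\bibitem[Thu97]{Thu97} W.~P.~Thurston, \emph{Three-manifolds, foliations and circles, I}, arXiv:math/9712268.

\end{thebibliography}

\end{document}
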